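\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scM}{\mathcal{M}}
\newcommand{\scY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\git}{/\!\!/}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title[Automorphism groups of K-semistable Fano manifolds]{Automorphism groups of K-semistable Fano manifolds and isometry groups of Einstein metrics}
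\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex linear algebraic group is the automorphism group of a K-semistable Fano manifold of Picard number two. Thus Matsushima's obstruction has no counterpart for K-semistability. More generally, we realise the orbits near the origin of any representation of a reductive group, together with their stabilisers, by deformations of a K\"ahler-Einstein Fano manifold. As an application, every compact Lie group is the full isometry group of a closed Einstein manifold of positive scalar curvature.
\end{abstract}

\maketitle

The oldest obstruction to the existence of a K\"ahler-Einstein metric on a Fano manifold comes from its symmetries: Matsushima showed that the automorphism group must be reductive \cite{YM}. Existence of such a metric is now known to be equivalent to K-polystability \cite{CDS,GT}, and the reductivity theorem has an algebraic proof, valid for singular K-polystable Fano varieties \cite{ABHX}.

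K-polystability is not an open condition, and the moduli stack of Fano varieties is built from the larger class of K-semistable ones \cite{Xu,XZ}. For these, reductivity can fail. The standard example is a threefold whose connected automorphism group is $\mathbb{G}_a$. It is a small deformation of the Mukai-Umemura threefold, whose deformations were studied by Tian \cite{GT97}; see \cite{Calabi}. Examples of this kind leave room for a weaker obstruction, such as a restriction on the unipotent radical or on the way a maximal torus acts on it. Our first result is that there is no such restriction.

\begin{theorem}\label{intro_groups}
Let $G$ be a complex linear algebraic group, not necessarily connected or reductive. Then there is a K-semistable Fano manifold $X$ with $\Aut(X)\cong G$ as algebraic groups. One can take $X$ to be rational, of Picard number two, and to admit a test configuration whose central fibre is a K\"ahler-Einstein Fano manifold.
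\end{theorem}

The small deformations of a K\"ahler-Einstein Fano manifold are governed by a representation of its automorphism group \cite{GS}. We deduce Theorem \ref{intro_groups} from the fact that every representation occurs inside such a deformation space.

\begin{theorem}\label{intro_main}
Let $R$ be a finite dimensional representation of a reductive group $H$. There is a saturated classical neighbourhood $B\subset R$ of the origin, and an $H$-equivariant family $(X_v)_{v\in B}$ of rational K-semistable Fano manifolds of Picard number two, such that:
\begin{itemize}
\item[(i)] every isomorphism $X_v\to X_{v'}$ is induced by a unique $h\in H$ with $hv=v'$;
\item[(ii)] $X_v$ admits a K\"ahler-Einstein metric if and only if the orbit $Hv$ is closed.
\end{itemize}
The family is the restriction of a smooth projective family over an $H$-invariant Zariski open subset of $R$.
\end{theorem}

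In Section \ref{examples} we also draw a Riemannian consequence.

\begin{theorem}\label{intro_einstein}
Every compact Lie group is isomorphic to the full isometry group of a closed, simply connected Einstein manifold of positive scalar curvature.
\end{theorem}

Without a condition on the curvature, such realisation problems are well understood. Brion showed that every connected algebraic group is the connected automorphism group of a smooth projective variety \cite{Brion}, and Florence realised every linear algebraic group as a full automorphism group \cite{Flo}. Bedford-Dadok and Saerens-Zame showed that every compact Lie group is the isometry group of some closed Riemannian manifold \cite{BD,SZ}. These theorems say nothing about K-stability or the Einstein equation. For smooth Fano threefolds, the connected automorphism groups are classified \cite{CPS}, and their relation to K-stability has been worked out family by family \cite{Calabi,ACC}.

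The difficulty is that openness of K-semistability only gives information on general members of a family, while varieties with prescribed symmetry are special. We therefore begin with one singular Fano variety $Z$ having a very large automorphism group, and prove directly that it is K-polystable. This is a computation of the type underlying Delcroix's criterion for spherical varieties \cite{Del}. The deformations of $Z$ are rich enough to smooth it and, at the same time, to cut its symmetry down to any given group. The idea of encoding a group in a tensor with three indices appears in work of Gordeev-Popov on automorphisms of algebras \cite{GP}. Our varieties have large dimension, and we do not know whether Theorem \ref{intro_groups} holds in Picard number one.

\

\noindent {\bf Notation and conventions:} We work over $\C$. A Fano variety is a projective klt variety $X$ with $-K_X$ ample, and a Fano manifold is a smooth one. Reductive groups need not be connected. We write $\pr(V)$ for the space of lines in $V$. A subset of a representation $R$ of $H$ is saturated if it is the preimage of a subset of $R\git H$. Topological terms refer to the Zariski topology, unless we say classical.

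\section{Preliminaries on K-stability}\label{preliminaries}

\subsection{Divisors and K-moduli}

Let $X$ be a Fano variety and $F$ a prime divisor over $X$, with log discrepancy $A_X(F)$. The order of vanishing along $F$ defines a decreasing filtration $\mathcal{F}^{\bullet}$ of each $H^0(X,-kK_X)$.

\begin{definition}\cite{BJ}\label{Sinvariant}
The \emph{expected vanishing order} of $F$ is
$$S_X(F)=\lim_{k\to\infty}\frac{\sum_{i} i\dim \big(\mathcal{F}^iH^0(X,-kK_X)/\mathcal{F}^{i+1}H^0(X,-kK_X)\big)}{k\dim H^0(X,-kK_X)},$$
where $k$ is sufficiently divisible.
\end{definition}

We verify K-polystability through Zhuang's equivariant form of the Fujita-Li criterion.

\begin{theorem}\cite[Corollary 4.14]{ZZ}\label{zhuang}
Let a reductive group act on a Fano variety $X$. If $A_X(F)>S_X(F)$ for every invariant prime divisor $F$ over $X$, then $X$ is K-polystable.
\end{theorem}

We also need the following parts of the construction of K-moduli; see \cite{Xu} for a complete account.

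\begin{theorem}\label{moduli}
\
\begin{itemize}
\item[(i)] K-semistability is open in $\Q$-Gorenstein families of Fano varieties \cite{BLX,Xu20}.
\item[(ii)] The K-semistable Fano varieties of fixed dimension and volume form an Artin stack $\scM$ of finite type, which has a good moduli space $\pi\colon\scM\to \mathrm{M}$. Its closed points are the K-polystable varieties \cite{ABHX}.
\item[(iii)] Every K-semistable Fano variety has a special test configuration with K-polystable central fibre \cite{LWX}.
\end{itemize}
\end{theorem}

As for any good moduli space, $\pi$ is a closed map and each of its fibres contains exactly one closed point \cite{Alper}.

\subsection{Slices}

The Kempf-Ness theorem states that a vector in a representation of a reductive group has closed orbit if it is a critical point, on its orbit, of a Hermitian norm invariant under a maximal compact subgroup \cite{KN}. Near a closed orbit we use Luna's theorem in the following form.

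\begin{theorem}\cite{Luna}\label{luna}
Let a reductive group $\Gamma$ act on a smooth polarised projective variety $Y$. Let $y\in Y^{ss}$ have closed orbit in $Y^{ss}$ and stabiliser $\Gamma_0$. Let $N$ be a representation of $\Gamma_0$, embedded equivariantly as a locally closed subvariety of $Y$ with origin $y$, such that $T_yY=N\oplus T_y(\Gamma y)$. Then the origin has a saturated open neighbourhood $N^{\circ}\subset N\cap Y^{ss}$ such that $N^{\circ}\git\Gamma_0\to Y^{ss}\git\Gamma$ is \'etale and
$$\Gamma\times^{\Gamma_0}N^{\circ}\longrightarrow Y^{ss}\times_{Y^{ss}\git\Gamma}(N^{\circ}\git\Gamma_0)$$
is an isomorphism. In particular, a point of $N^{\circ}$ with closed $\Gamma_0$-orbit has closed $\Gamma$-orbit in $Y^{ss}$.
\end{theorem}

\section{Steiner varieties}\label{steiner}

This section contains the proof of Theorem \ref{intro_main}. We fix an integer $m\geq 2$ and vector spaces $A$ and $U$ of dimensions
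$$a\geq 2,\qquad u=2a.$$
These will be chosen in Section \ref{encoding}. Let $\bA=A_1\oplus\cdots\oplus A_m$ and $\bU=U_1\oplus\cdots\oplus U_m$ be sums of copies of $A$ and $U$. Let $\Gr$ be the Grassmannian of subspaces $\Lambda\subset \bA\otimes\bU$ of codimension $mau$, with its Pl\"ucker polarisation and its action of
$$\Gamma=PGL(\bA)\times PGL(\bU).$$

\subsection{The variety of a subspace}

For $\Lambda\in\Gr$ put $W_\Lambda=(\bA\otimes\bU)/\Lambda$, so that $W_\Lambda^*$ is a space of bilinear forms on $\bA\times\bU$.

\begin{definition}
The \emph{Steiner variety} of $\Lambda$ is the scheme
$$X_\Lambda=\{([x],[y])\in\pr(\bU)\times\pr(W_\Lambda^*) : y(\alpha\otimes x)=0 \mbox{ for all }\alpha\in\bA\}.$$
We call $\Lambda$ \emph{regular} if it contains no non-zero tensor of the form $\alpha\otimes x$.
\end{definition}

Regularity is an open condition, and the $X_\Lambda$ form a $\Gamma$-equivariant family over $\Gr$. Each is cut out of $\pr^{mu-1}\times\pr^{mau-1}$ by $ma$ equations of bidegree $(1,1)$. When it has the expected dimension, its anticanonical bundle is the ample bundle
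\begin{equation}\label{anticanonical}
\scO\big(m(u-a),\,ma(u-1)\big).
\end{equation}

If $\Lambda$ is regular, there is an exact sequence of vector bundles on $\pr(\bU)$
\begin{equation}\label{sequence}
0\to\bA\otimes\scO(-1)\to W_\Lambda\otimes\scO\to E_\Lambda\to 0,
\end{equation}
and $X_\Lambda=\pr(E_\Lambda^*)$. Hence $X_\Lambda$ is a rational Fano manifold of Picard number two. The bundle $E_\Lambda$ is a Steiner bundle, and the next lemma rests on the standard correspondence between such bundles and tensors \cite{DK}.

\begin{lemma}\label{isomorphisms}
Let $\Lambda,\Lambda'\in\Gr$, with $\Lambda$ regular. Every isomorphism $X_\Lambda\to X_{\Lambda'}$ is induced by a unique $\gamma\in\Gamma$ with $\gamma\Lambda=\Lambda'$.
\end{lemma}

\begin{proof}
Both projections of any Steiner variety are surjective, and their fibres are linear spaces of positive dimension. Since the Picard number is two, they are the two extremal contractions, of $X_\Lambda$ and of $X_{\Lambda'}$ alike. Their targets have different dimensions, so the isomorphism covers an automorphism of $\pr(\bU)$. Comparing the dimensions of fibres shows that $\Lambda'$ is regular.

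After acting by $PGL(\bU)$, we may assume that the isomorphism covers the identity. It then comes from an isomorphism $E_\Lambda\cong E_{\Lambda'}\otimes\scO(l)$, and $l=0$ by comparing first Chern classes. By \eqref{sequence} we have $H^0(E_\Lambda)=W_\Lambda$, and the kernel of the evaluation map is $\bA\otimes\scO(-1)$. We obtain $g\in GL(\bA)$ such that the induced map $W_\Lambda\to W_{\Lambda'}$ sends the class of $\alpha\otimes x$ to that of $g\alpha\otimes x$. Thus $(g,1)$ takes $\Lambda$ to $\Lambda'$ and induces the given isomorphism.

Finally, suppose that $(g,h)$ fixes $\Lambda$ and acts trivially on $X_\Lambda$. Then $h$ is a scalar. The induced automorphism of $E_\Lambda$ is also a scalar, and hence so is $g$.
\end{proof}

\subsection{The block diagonal variety}

Let
$$\Lambda_0=\bigoplus_{i\neq j}A_i\otimes U_j,\qquad Z=X_{\Lambda_0}.$$
The space $W_{\Lambda_0}^*$ consists of the block diagonal forms $y=(y_1,\dots,y_m)$, with $y_j\in\Hom(U,A^*)$. The equations of $Z$ are $y_jx_j=0$ for $1\leq j\leq m$.

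A block diagonal form of rank one lies in a single block. It follows that the stabiliser $\Gamma_0\subset\Gamma$ of $\Lambda_0$ permutes the blocks, and so is the image of the reductive group
$$(GL(A)\times GL(U))^m\rtimes \mathfrak{S}_m.$$

\begin{proposition}\label{polystable}
The scheme $Z$ has the expected dimension, and is a K-polystable Fano variety with canonical Gorenstein singularities.
\end{proposition}

We first describe the co-ordinate ring of $Z$. Let
$$C=\{(x,y)\in U\times\Hom(U,A^*): yx=0\}.$$
For $p\geq 0$ and a partition $\lambda=(\lambda_1\geq\dots\geq\lambda_a\geq0)$, let $V_{p,\lambda}$ be the irreducible $GL(U)$-module of highest weight $(\lambda_1,\dots,\lambda_a,0,\dots,0,-p)$. We write $\mathbb{S}_\lambda$ for the Schur functor and $|\lambda|=\sum_i\lambda_i$.

\begin{lemma}\label{cone}
The scheme $C$ is an irreducible normal complete intersection of codimension $a$, with canonical singularities. Its co-ordinate ring is
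$$\C[C]=\bigoplus_{p,\lambda}V_{p,\lambda}\otimes \mathbb{S}_\lambda A.$$
The summand indexed by $(p,\lambda)$ contains a non-zero function
\begin{equation}\label{highest}
\xi(x)^p\prod_{i=1}^a\Delta_i(y)^{\lambda_i-\lambda_{i+1}},
\end{equation}
where $\xi$ is linear, $\Delta_i$ is an $i\times i$ minor and $\lambda_{a+1}=0$.
\end{lemma}

\begin{proof}
The locus $x\neq0$ is a vector bundle over $U\setminus\{0\}$, of dimension $u+au-a$. The locus $x=0$ has dimension $au$, which is smaller by $u-a\geq2$. So $C$ is an irreducible complete intersection which is smooth in codimension one, and is therefore normal.

Blow up $\{x=0\}$ in $U\times\Hom(U,A^*)$. The strict transform $\widetilde C$ is the total space of $\scO(-1)\oplus\Hom(\mathcal{Q},A^*)$ over $\pr(U)$, where $\mathcal{Q}$ is the tautological quotient bundle. It is smooth. Each of the $a$ equations vanishes to order one on the exceptional divisor, so by adjunction the discrepancy is $u-1-a>0$. Thus $C$ is canonical.

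By normality and the Cauchy formula,
$$\C[C]=H^0(\widetilde C,\scO)=\bigoplus_{p,\lambda}H^0\big(\pr(U),\scO(p)\otimes \mathbb{S}_\lambda\mathcal{Q}\big)\otimes \mathbb{S}_\lambda A,$$
and the Borel-Weil theorem gives the decomposition. Take $\xi$ and the $\Delta_i$ to be highest weight vectors. They are non-zero on $C$, since $C$ surjects onto both factors. Then \eqref{highest} is a highest weight vector whose weight is that of the summand $(p,\lambda)$. As the decomposition is multiplicity free, it lies in that summand.
\end{proof}

The variety $Z$ is the free quotient by $(\C^*)^2$ of an open subset of $C^m$, whose complement has codimension at least two. So $Z$ is a canonical Gorenstein Fano variety of the expected dimension, and $H^0(Z,\scO(p,q))$ is the part of $\C[C]^{\otimes m}$ of bidegree $(p,q)$. By \eqref{anticanonical}, $H^0(Z,-kK_Z)$ is a multiplicity free module for $(GL(A)\times GL(U))^m$. Its summands are indexed by the integer points $(p_j,\lambda^j)_{j=1}^m$ of $k\mathcal{P}$, where $\mathcal{P}$ is the polytope
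$$p_j\geq0,\quad \lambda^j_1\geq\dots\geq\lambda^j_a\geq0,\quad \sum_jp_j=m(u-a),\quad \sum_j|\lambda^j|=ma(u-1).$$

By the Weyl dimension formula, the dimension of a summand is a polynomial in its index. The term of top degree is a positive multiple of
\begin{equation}\label{density}
\prod_{j=1}^m\Big(p_j^{\,u-a-1}\,J(\lambda^j)\prod_{i=1}^a(\lambda^j_i+p_j)\Big),\qquad J(\lambda)=\prod_i\lambda_i^{u-a-1}\prod_{i<l}(\lambda_i-\lambda_l)^2.
\end{equation}
Let $\E$ denote expectation for the probability measure on $\mathcal{P}$ with density proportional to \eqref{density}, and write $\lambda=\lambda^1$. By symmetry, $\E|\lambda|=a(u-1)$. For $1\leq r\leq a-1$ put
$$s_r=\sum_{i>a-r}\lambda_i,\qquad c_r=\sum_{i>a-r}(a+u-2i)=r(u-a+r-1).$$

\begin{lemma}\label{barycentre}
We have $\E[s_r]<c_r$ for $1\leq r\leq a-1$.
\end{lemma}

\begin{proof}
Let $e_k$ be the $k$-th elementary symmetric polynomial. For $0\leq k\leq a$, let $\E_k$ denote expectation on the cone $\lambda_1\geq\dots\geq\lambda_a\geq0$, for the density proportional to $e^{-|\lambda|}e_k(\lambda)J(\lambda)$. Since $e_kJ$ is homogeneous, $|\lambda|$ and $\lambda/|\lambda|$ are independent for this measure, and
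$$\E_k|\lambda|=a+\deg (e_kJ)=a(u-1)+k.$$
Put $f_k=\E_k[s_r/|\lambda|]$.

Now condition the measure on $\mathcal{P}$ on all of the $p_j$ and on $\lambda^2,\dots,\lambda^m$; this fixes $|\lambda|$. Since $\prod_i(\lambda_i+p_1)=\sum_k p_1^{a-k}e_k(\lambda)$, the conditional law of $\lambda/|\lambda|$ is a convex combination of its laws for the $\E_k$. Hence $\E[s_r]\leq a(u-1)\max_kf_k$, and it suffices to prove that
$$f_k<f:=\frac{c_r}{a(u-1)}=\frac ra\Big(1-\frac{a-r}{u-1}\Big).$$

We integrate by parts with the vector field $\theta=\sum_{i>a-r}\lambda_i\partial_i$, which has divergence $r$. There are no boundary terms, because $J$ vanishes on the boundary of the cone. This gives
\begin{align*}
\E_k[s_r]&=r+\E_k[\theta\log J]+\E_k[\theta\log e_k]\\
&=c_r-2\,\E_k\Big[\sum_{l\leq a-r<i}\frac{\lambda_i}{\lambda_l-\lambda_i}\Big]+\E_k[\theta\log e_k].
\end{align*}
The sum in brackets is at least $(a-r)s_r/|\lambda|$. The quantities $\lambda_i\partial_ie_k$ are non-increasing in $i$ and add up to $ke_k$, so $\theta\log e_k\leq rk/a$. As $\E_k[s_r]=f_k\,\E_k|\lambda|$, we obtain
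$$f_k\big(a(u-1)+k+2(a-r)\big)\leq c_r+\frac{rk}{a}.$$
On the other hand,
$$f\big(a(u-1)+k+2(a-r)\big)=c_r+\frac{rk}a+\frac{r(a-r)}{a(u-1)}\big(2(u-a+r-1)-k\big).$$
The last term is positive, since $u=2a$ and $k\leq a$. Thus $f_k<f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{polystable}]
Let $F$ be a $\Gamma_0$-invariant prime divisor over $Z$. Trivialise $\scO(1,0)$ and $\scO(0,1)$ at its centre, so that the entries of the $x_j$ and $y_j$ lie in the valuation ring of $F$. Some entry of $x$ and some entry of $y$ are units. By $\mathfrak{S}_m$-invariance, this holds for each $x_j$ and each $y_j$. Moreover, the orders
$$0=\delta_1\leq\delta_2\leq\dots\leq\delta_a$$
of the elementary divisors of $y_j$ are independent of $j$.

The filtration defined by $F$ consists of $(GL(A)\times GL(U))^m$-submodules. Hence $\ord_F$ is constant on the non-zero elements of an irreducible submodule. In particular, every non-zero linear form in $x_j$ has order $0$, and every $i\times i$ minor of $y_j$ has order $\delta_1+\dots+\delta_i$. By \eqref{highest}, the order on the summand $(p_j,\lambda^j)_j$ is $\sum_{i,j}\delta_i\lambda^j_i$. Since there are no multiplicities, each step of the filtration is a sum of these summands. Passing to the limit in Definition \ref{Sinvariant}, we get
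\begin{equation}\label{S}
S_Z(F)=m\sum_i\delta_i\,\E[\lambda_i].
\end{equation}

We next bound the log discrepancy. Near the centre of $F$, the first entry of each $x_j$ is invertible. So the equation $y_jx_j=0$ expresses the first column of $y_j$ in terms of the remaining $a\times(u-1)$ matrix $y'_j$, which has the same elementary divisors. Apply Gaussian elimination, always choosing a pivot of least order. After permuting rows and columns, this gives
$$y'_j=P_j\operatorname{diag}(d_{j1},\dots,d_{ja})\,Q_j,\qquad \ord_F d_{ji}=\delta_i.$$
Here $P_j$ is lower unitriangular of size $a\times a$, the matrix $Q_j$ is upper unitriangular of size $a\times(u-1)$, and both have entries in the valuation ring.

Normalise the first entry of $x_1$ and the entry $d_{11}$ of $y_1'$ to be $1$. The other entries of the $x_j$ and $y'_j$ are then co-ordinates on an open subset of $Z$ meeting the centre of $F$. The change of variables from $y_j'$ to $(P_j,d_{ji},Q_j)$ is triangular, with Jacobian $\pm\prod_id_{ji}^{(a-i)+(u-1-i)}$. So a local generator of $K_Z$ is
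$$\Big(\prod_{i,j}d_{ji}^{\,a+u-2i}\Big)\;dx\wedge dP\wedge dQ\wedge\bigwedge_{(j,i)\neq(1,1)}d\log d_{ji}.$$
The form following the bracket has at most a simple pole along $F$. Therefore
\begin{equation}\label{A}
A_Z(F)\geq m\sum_i\delta_i(a+u-2i).
\end{equation}

Subtracting \eqref{S} from \eqref{A} and summing by parts,
$$A_Z(F)-S_Z(F)\geq m\sum_{r=1}^{a-1}(\delta_{a-r+1}-\delta_{a-r})(c_r-\E[s_r]).$$
By Lemma \ref{barycentre} this is positive, unless all the $\delta_i$ vanish. In that case $S_Z(F)=0<A_Z(F)$. We conclude by Theorem \ref{zhuang}.
\end{proof}

\subsection{Nearby Steiner varieties}

Choose Hermitian metrics on $A$ and $U$. The two partial traces of the orthogonal projection of $\bA\otimes\bU$ onto $\Lambda_0$ are scalars. So the Pl\"ucker vector of $\Lambda_0$ is a critical point of the norm on its $SL(\bA)\times SL(\bU)$-orbit. By the Kempf-Ness theorem, $\Lambda_0$ lies in $\Gr^{ss}$ and has closed orbit there.

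Let $\Gr^{K}\subset \Gr^{ss}$ be the set of $\Lambda$ for which $X_\Lambda$ is a K-semistable Fano variety of the expected dimension. It contains $\Lambda_0$, and it is open. Indeed, the family is flat and Gorenstein over the open set where the dimension is as expected. Gorenstein singularities are klt exactly when they are rational, which is an open condition \cite{Elkik}. Theorem \ref{moduli} (i) then applies.

We now compare GIT with K-stability near $\Lambda_0$. The argument is of a kind familiar from the explicit study of K-moduli, as in \cite{OSS}.

\begin{lemma}\label{versal}
Let $\scY\to T$ be a flat projective family of Fano varieties over a scheme of finite type, with $\scY_0\cong X_\Lambda$ for some $0\in T$ and $\Lambda\in\Gr^K$. After replacing $T$ by an \'etale neighbourhood of $0$, there is a morphism $T\to\Gr^K$, $t\mapsto\Lambda(t)$, with $\Lambda(0)=\Lambda$ and $\scY_t\cong X_{\Lambda(t)}$ for all closed points $t$.
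\end{lemma}

\begin{proof}
For $p,q\geq0$ and $0\leq i\leq ma$, the bundle $\scO(p-i,q-i)$ on $\pr^{mu-1}\times\pr^{mau-1}$ has no higher cohomology. The Koszul resolution then shows that $\scO(p,q)$ has no higher cohomology on $X_\Lambda$. It also shows that the sections of $\scO(1,0)$, $\scO(0,1)$ and $\scO(1,1)$ on $X_\Lambda$ are $\bU^*$, $W_\Lambda$ and $(\bU^*\otimes W_\Lambda)/\bA$ respectively.

As $H^2(X_\Lambda,\scO)=0$, these line bundles extend to $\scY$ over an \'etale neighbourhood of $0$. Their direct images are locally free near $0$ and commute with base change. After shrinking $T$, we obtain a closed embedding $\scY\subset\pr(\bU)\times\pr(W_\Lambda^*)\times T$. The forms of bidegree $(1,1)$ vanishing on the fibres make up a subbundle of $\bU^*\otimes W_\Lambda\otimes\scO_T$, which we identify with $\bA\otimes\scO_T$, extending the identification at $0$. This is a family of linear maps $\bA\otimes\bU\to W_\Lambda$, surjective near $0$. Let $\Lambda(t)$ be the kernel; it lies in $\Gr^K$ for $t$ near $0$. Then $\scY_t\subset X_{\Lambda(t)}$ are varieties of the same dimension, so they are equal.
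\end{proof}

\begin{proposition}\label{comparison}
There is a $\Gamma$-invariant open neighbourhood $\Omega\subset\Gr^K$ of $\Lambda_0$ with the following property. If $\Lambda\in\Omega$ is regular and has closed orbit in $\Gr^{ss}$, then $X_\Lambda$ is K-polystable.
\end{proposition}

\begin{proof}
By Lemma \ref{versal}, applied to an atlas, the image $\mathcal{U}$ of $\Gr^K\to\scM$ is open. The closed set $\pi(\scM\setminus\mathcal{U})$ does not contain $\pi([Z])$. Otherwise $\scM\setminus\mathcal{U}$ would contain the unique closed point of that fibre, which is $[Z]$ by Proposition \ref{polystable}. Let $\Omega\subset\Gr^K$ be the preimage of the complement of this closed set.

Let $\Lambda$ be as in the statement, and take a special test configuration of $X_\Lambda$ with K-polystable central fibre $X'$. Since $\pi([X'])=\pi([X_\Lambda])$, we have $X'\cong X_{\Lambda'}$ for some $\Lambda'\in\Gr^K$. Apply Lemma \ref{versal} to the test configuration. By Lemma \ref{isomorphisms}, $\Lambda(t)$ lies in $\Gamma\Lambda$ for general $t$. So $\Lambda'$ lies in the closure of $\Gamma\Lambda$ in $\Gr^{ss}$, which is $\Gamma\Lambda$ itself. Hence $X_\Lambda\cong X'$.
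\end{proof}

Put $W_0=\bigoplus_kA_k\otimes U_k$. We use the $\Gamma_0$-equivariant chart
$$\Hom(\Lambda_0,W_0)\to\Gr,\qquad w\mapsto\Lambda_w=\{z-w(z):z\in\Lambda_0\}.$$
An element $w$ has components $w_{ij}^k\colon A_i\otimes U_j\to A_k\otimes U_k$ for $i\neq j$, which we view as endomorphisms of $A\otimes U$. The group $\mathfrak{S}_m$ permutes the indices. An element $(g_j,h_j)_j$ of the identity component $\Gamma_0^{\circ}$ acts by
$$w_{ij}^k\mapsto(g_k\otimes h_k)\,w^k_{ij}\,(g_i\otimes h_j)^{-1}.$$

Tangent vectors to the orbit $\Gamma\Lambda_0$ only have components with $k\in\{i,j\}$. So we can choose a $\Gamma_0$-invariant complement $N$ to this tangent space which contains every $w$ supported on triples $(i,j,k)$ of distinct indices. Let $N^{\circ}\subset N$ be as in Theorem \ref{luna}.

\subsection{The family of a representation}\label{encoding}

Let $H$ and $R$ be as in Theorem \ref{intro_main}. Choose a faithful representation $H\subset SL(V)$ which contains $R$ as a subrepresentation. For $d\geq1$ put
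$$M=\bigoplus_{i=0}^dV^{\otimes i},\qquad A=M\otimes\C^2,\qquad U=M\otimes\C^4,\qquad \scE=\End_H(A\otimes U).$$
Since $M$ contains both $V$ and the trivial representation, $H$ embeds in $PGL(A)\times PGL(U)$, and hence diagonally in $\Gamma_0^{\circ}$.

\begin{lemma}\label{centraliser}
For $d$ sufficiently large, the following holds. If $g\in GL(A)$ and $h\in GL(U)$ are such that $g\otimes h$ commutes with $\scE$, then $([g],[h])\in H$.
\end{lemma}

\begin{proof}
Let $GL(V)$ act on $\C[\End V]$ by right translation. The cosets $\gamma H$, for $\gamma\in GL(V)$, are closed in $\End V$. They are therefore separated by a finite set of generators of $\C[\End V]^H$, and any $\gamma$ fixing these generators lies in $H$. The generators lie in a polynomial representation of $GL(V)$, which embeds in a sum of tensor powers of $V$. So, for $d$ large, any $\gamma\in GL(V)$ fixing $M^H$ pointwise lies in $H$.

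Now $g$ commutes with $\End_H(A)$, which contains $\End(\C^2)$ and the projections to the $V^{\otimes i}\otimes\C^2$. Hence $g=(\bigoplus_i g^{(i)})\otimes\id$ with $g^{(i)}\in GL(V^{\otimes i})$, and similarly for $h$. Rescale so that $g^{(0)}=h^{(0)}=1$. For $i<d$, the identifications
$$V^{\otimes i}\otimes V\to V^{\otimes (i+1)}\otimes V^{\otimes0},\qquad V\otimes V^{\otimes i}\to V^{\otimes 0}\otimes V^{\otimes(i+1)}$$
of summands of $M\otimes M$ define elements of $\scE$. Thus $g^{(i+1)}=g^{(i)}\otimes h^{(1)}$ and $h^{(i+1)}=g^{(1)}\otimes h^{(i)}$. It follows that $g^{(i)}=h^{(i)}=\gamma^{\otimes i}$ for one $\gamma\in GL(V)$. Each element of $M^H$ defines an $H$-equivariant map $V^{\otimes0}\to M$, so it is fixed by $\gamma$. Therefore $\gamma\in H$.
\end{proof}

Fix such a $d$, and a Hermitian metric on $V$ invariant under a maximal compact subgroup of $H$. Then $\scE$ is closed under adjoints, so it is spanned by its unitary elements. Choose $m\geq\max(16,\dim\scE+4)$, and unitary elements $\varphi_2,\dots,\varphi_{m-1}$ spanning $\scE$, with $\varphi_2=\varphi_3=\id$.

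We divide the triples $(i,j,k)$ of distinct indices into three classes:
\begin{itemize}
\item[(i)] the \emph{cyclic} triples $(k+1,k+s,k)$, for $2\leq s\leq m-1$, with indices modulo $m$;
\item[(ii)] the \emph{marked} triples $(i,i+1,i+2)$, for $1\leq i\leq m-2$;
\item[(iii)] all others, which we call \emph{free}.
\end{itemize}
For each pair $i\neq j$, there are at least $m-4$ free triples $(i,j,k)$.

\begin{definition}
Let $\Theta\subset N$ be the linear space of those $w$ with
$$w_{k+1,k+s}^k=t\varphi_s \mbox{ on cyclic triples},\qquad w_{ij}^k=\id_{M\otimes M}\otimes\,\omega_{ij}^k\mbox{ on free triples},$$
and all other components zero. Here $t\in\C$ and $\omega^k_{ij}\in\End(\C^2\otimes\C^4)$ are arbitrary.
\end{definition}

The group $H$ fixes $\Theta$ pointwise. The free triples serve to smooth $Z$, while the cyclic and marked triples remove the unwanted symmetries.

\begin{lemma}\label{smoothing}
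For general $w\in\Theta$, the subspace $\Lambda_w$ is regular.
\end{lemma}

\begin{proof}
It is enough to find one such $w$, and we take $t=0$. Then $\Lambda_w$ is the kernel of $\id_{M\otimes M}\otimes\,\tau$, where $\tau\colon(\C^2)^m\otimes(\C^4)^m\to(\C^2\otimes\C^4)^m$ is given by
$$\tau(\alpha\otimes x)_k=\alpha_k\otimes x_k+\sum_{(i,j,k)\text{ free}}\omega_{ij}^k(\alpha_i\otimes x_j).$$
By applying linear forms to the two factors $M$, we reduce to showing that $\tau(\alpha\otimes x)\neq0$ for all non-zero $\alpha$ and $x$.

This is clear if $\alpha$ and $x$ are both supported at the same single index. Otherwise $\alpha_i\otimes x_j\neq0$ for some $i\neq j$. The set of $\omega$ with $\tau(\alpha\otimes x)=0$ then has codimension at least $8(m-4)$. The pair $([\alpha],[x])$ varies in a space of dimension $6m-2$, and $6m-2<8(m-4)$. So a general $\omega$ has the required property.
\end{proof}

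Fix a general $w_0\in\Theta$. Since $0\in\Theta$, we may assume that $w_0\in N^{\circ}$ and $\Lambda_{w_0}\in\Omega$. We may also assume that $\Lambda_{w_0}$ is regular, that $t\neq0$, and that all the $\omega_{ij}^k$ are invertible.

For $v\in R\subset V$, let $\iota(v)\in\End(M)$ send $1\in V^{\otimes 0}$ to $v$ and kill the other summands. We let it act on $A\otimes U$ through the first factor $M$. Define $w(v)\in N$ by adding $\iota(v)$ to the component of $w_0$ at the free triple $(1,2,4)$. This component remains invertible, since $\iota(v)$ is nilpotent and commutes with it. The map $v\mapsto w(v)$ is injective and $H$-equivariant.

\begin{lemma}\label{orbits}
Let $v,v'\in R$.
\begin{itemize}
\item[(i)] If $\gamma\in\Gamma_0$ satisfies $\gamma w(v)=w(v')$, then $\gamma\in H$ and $\gamma v=v'$.
\item[(ii)] If $Hv$ is closed in $R$, then $\Gamma_0w(v)$ is closed in $N$.
\end{itemize}
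\end{lemma}

\begin{proof}
Write $w(v)=w'+w''(v)$ as the sum of its cyclic and free parts. We first show that the stabiliser of $w'$ in $\Gamma_0^\circ$ is $H$. If $(g_j,h_j)_j$ fixes $w'$, then $\varphi_2=\varphi_3=\id$ gives
$$g_k\otimes h_k=g_{k+1}\otimes h_{k+2}=g_{k+1}\otimes h_{k+3}$$
for all $k$. So the $h_j$ are all equal, and then so are the $g_j$. Now $g_1\otimes h_1$ commutes with every $\varphi_s$, and Lemma \ref{centraliser} applies.

(i) Among triples of distinct indices, both $w(v)$ and $w(v')$ vanish exactly at the marked ones. So the permutation underlying $\gamma$ preserves the set of marked triples. It fixes $1$, the only index which occurs first but never second in a marked triple. By induction it fixes every index. Hence $\gamma\in\Gamma_0^\circ$, and $\gamma$ fixes $w'$. So $\gamma\in H$, and $w(\gamma v)=w(v')$ gives $\gamma v=v'$.

(ii) Let $\xi_j\in\End (A)$ and $\eta_j\in\End (U)$ be Hermitian. As the $\varphi_s$ are unitary, the derivative of $\|w'\|^2$ in the direction $(\xi_j,\eta_j)_j$ is
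$$2|t|^2\sum_{(i,j,k)\text{ cyclic}}\big(u\tr\xi_k+a\tr\eta_k-u\tr\xi_i-a\tr\eta_j\big).$$
This vanishes, because the set of cyclic triples is invariant under translation modulo $m$. By the Kempf-Ness theorem, $\Gamma_0^\circ w'$ is closed.

Suppose that $\gamma_nw(v)$ converges in the classical topology, with $\gamma_n\in\Gamma_0^\circ$. Then $\gamma_nw'$ converges in $\Gamma_0^{\circ}w'\cong\Gamma_0^\circ/H$. So we can write $\gamma_n=\beta_nh_n$, with $h_n\in H$ and $\beta_n$ convergent in $\Gamma_0^\circ$. Now $w(h_nv)$ converges, and hence so does $h_nv$. Its limit lies in $Hv$, so the limit of $\gamma_nw(v)$ lies in $\Gamma_0^{\circ}w(v)$. This orbit is therefore closed, and $\Gamma_0w(v)$ is a finite union of its translates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_main}]
Put $X_v=X_{\Lambda_{w(v)}}$. Consider the set of $v$ such that $w(v)\in N^\circ$ and $\Lambda_{w(v)}$ is a regular point of $\Omega$. It is open and $H$-invariant, and it contains $0$. Over it, the $X_v$ form an $H$-equivariant family of rational K-semistable Fano manifolds of Picard number two. Since $H$ is reductive, this set contains a saturated open neighbourhood of $0$.

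The map $R\to N\git\Gamma_0$ induced by $w$ factors through $R\git H$. We can therefore shrink to a saturated classical neighbourhood $B$, on whose image the \'etale map $N^\circ\git\Gamma_0\to\Gr^{ss}\git\Gamma$ is injective.

Let $v,v'\in B$. By Lemma \ref{isomorphisms}, an isomorphism $X_v\to X_{v'}$ is induced by a unique $\gamma\in\Gamma$ taking $\Lambda_{w(v)}$ to $\Lambda_{w(v')}$. By the choice of $B$, the points $w(v)$ and $w(v')$ have the same image in $N^\circ\git\Gamma_0$. Theorem \ref{luna} then gives $[\gamma,w(v)]=[1,w(v')]$ in $\Gamma\times^{\Gamma_0}N^\circ$. That is, $\gamma\in\Gamma_0$ and $\gamma w(v)=w(v')$. Part (i) now follows from Lemma \ref{orbits} (i).

If $Hv$ is closed, then $\Lambda_{w(v)}$ has closed orbit in $\Gr^{ss}$, by Lemma \ref{orbits} (ii) and Theorem \ref{luna}. So $X_v$ is K-polystable by Proposition \ref{comparison}. If $Hv$ is not closed, take $v'\in\overline{Hv}\setminus Hv$, which lies in $B$ as $B$ is saturated. Then $[X_{v'}]$ is in the closure of $[X_v]$ in $\scM$, and differs from it by (i). So $X_v$ is not K-polystable. Part (ii) follows, as a Fano manifold is K\"ahler-Einstein exactly when it is K-polystable \cite{CDS,GT}.
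\end{proof}

\section{Examples}\label{examples}

We now choose particular representations, and so prove Theorems \ref{intro_groups} and \ref{intro_einstein}.

\subsection{Stabilisers of lines}

Let $G\subset GL_n$ be a linear algebraic group. By Chevalley's theorem, $G$ is the stabiliser of a line $\C v$ in some representation $R$ of $GL_n$. It acts on this line by a character $\chi$. Let $H=GL_n\times\C^*$, with the second factor acting on $R$ by scalars. Then
$$H_v=\{(g,\chi(g)^{-1}):g\in G\}\cong G.$$

Apply Theorem \ref{intro_main}. All $H$-invariant polynomials on $R$ are constant, so $B=R$. The homomorphism of algebraic groups $H_v\to\Aut(X_v)$ is bijective, and hence an isomorphism. The restriction of the family to $\C v$ is a test configuration for $X_v$. Its central fibre $X_0$ is smooth and K\"ahler-Einstein. This proves Theorem \ref{intro_groups}.

\subsection{The trivial representation}

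Let $K$ be a compact Lie group and let $H$ be its complexification, so that $K$ is a maximal compact subgroup of $H$. Take $R=\C$ with the trivial action. Every orbit is closed, so each $X_v$ has a K\"ahler-Einstein metric, and $\Aut(X_v)\cong H$. Being Fano, $X_v$ is simply connected, and its Einstein constant is positive.

We first choose $v$ so that $X_v$ has no anti-holomorphic automorphism. Bases of $\bA$ and $\bU$ give real structures on $\Gr$ and on the quotient map $q\colon\Gr^{ss}\to\Gr^{ss}\git\Gamma$. The complex conjugate of $X_\Lambda$ is $X_{\overline\Lambda}$. If $X_v$ has an anti-holomorphic automorphism, then $q(\Lambda_{w(v)})$ is a real point by Lemma \ref{isomorphisms}. The orbits of the $\Lambda_{w(v)}$ are closed and distinct, so the holomorphic map $v\mapsto q(\Lambda_{w(v)})$ is injective. It therefore cannot take only real values. Fix $v$ with non-real image, and put $X=X_v$.

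Next, the K\"ahler-Einstein metric has irreducible holonomy. Otherwise, by the de Rham decomposition, $X$ would be a product of two complex manifolds of positive dimension. The two projections would be its extremal contractions. This is impossible, since the dimensions of their targets add up to $\dim X+ma$.

The parallel endomorphisms of the real tangent bundle thus form a division algebra containing the complex structure $I$. This algebra is not the quaternions, as the metric is not Ricci-flat. So the only parallel complex structures are $\pm I$, and every isometry is holomorphic or anti-holomorphic. By the choice of $v$, the isometry group $K'$ is a compact subgroup of $\Aut(X)$.

By Matsushima's theorem \cite{YM}, the Lie algebra of $\Aut(X)$ is the complexification of that of $K'$. By Bando-Mabuchi \cite{BM}, the identity component of $\Aut(X)$ acts transitively on the K\"ahler-Einstein metrics in $c_1(X)$, so $K'$ meets every component of $\Aut(X)$. Hence $K'$ is a maximal compact subgroup of $H$, and is conjugate to $K$. This proves Theorem \ref{intro_einstein}.

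\begin{thebibliography}{99}

\bibitem{ACC}
H.~Abban, P.~Cascini, and I.~Cheltsov.
\newblock A Matsushima theorem for K-polystable polarised smooth Fano threefolds.
\newblock arXiv:2604.20440, 2026.

\bibitem{Alper}
J.~Alper.
\newblock Good moduli spaces for Artin stacks.
\newblock {\em Ann. Inst. Fourier}, 63, 2013.

\bibitem{ABHX}
J.~Alper, H.~Blum, D.~Halpern-Leistner, and C.~Xu.
\newblock Reductivity of the automorphism group of K-polystable Fano varieties.
\newblock {\em Invent. Math.}, 222, 2020.

\bibitem{Calabi}
C.~Araujo, A.-M.~Castravet, I.~Cheltsov, K.~Fujita, A.-S.~Kaloghiros, J.~Martinez-Garcia, C.~Shramov, H.~S\"u{\ss}, and N.~Viswanathan.
\newblock {\em The Calabi problem for Fano threefolds}.
\newblock London Math. Soc. Lecture Note Series 485, Cambridge University Press, 2023.

\bibitem{BM}
S.~Bando and T.~Mabuchi.
\newblock Uniqueness of Einstein K\"ahler metrics modulo connected group actions.
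\newblock In {\em Algebraic geometry, Sendai, 1985}, Adv. Stud. Pure Math. 10, 1987.

\bibitem{BD}
E.~Bedford and J.~Dadok.
\newblock Bounded domains with prescribed group of automorphisms.
\newblock {\em Comment. Math. Helv.}, 62, 1987.

\bibitem{BJ}
H.~Blum and M.~Jonsson.
\newblock Thresholds, valuations, and K-stability.
\newblock {\em Adv. Math.}, 365, 2020.

\bibitem{BLX}
H.~Blum, Y.~Liu, and C.~Xu.
\newblock Openness of K-semistability for Fano varieties.
\newblock {\em Duke Math. J.}, 171, 2022.

\bibitem{Brion}
M.~Brion.
\newblock On automorphisms and endomorphisms of projective varieties.
\newblock In {\em Automorphisms in birational and affine geometry}, Springer, 2014.

\bibitem{CPS}
I.~Cheltsov, V.~Przyjalkowski, and C.~Shramov.
\newblock Fano threefolds with infinite automorphism groups.
\newblock {\em Izv. Math.}, 83, 2019.

\bibitem{CDS}
X.~Chen, S.~Donaldson, and S.~Sun.
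\newblock K\"ahler-Einstein metrics on Fano manifolds, I--III.
\newblock {\em J. Amer. Math. Soc.}, 28, 2015.

\bibitem{Del}
T.~Delcroix.
\newblock K-stability of Fano spherical varieties.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 53, 2020.

\bibitem{DK}
I.~Dolgachev and M.~Kapranov.
\newblock Arrangements of hyperplanes and vector bundles on $\pr^n$.
\newblock {\em Duke Math. J.}, 71, 1993.

\bibitem{Elkik}
R.~Elkik.
\newblock Singularit\'es rationnelles et d\'eformations.
\newblock {\em Invent. Math.}, 47, 1978.

\bibitem{Flo}
M.~Florence.
\newblock Realisation of linear algebraic groups as automorphism groups.
\newblock arXiv preprint, 2023.

\bibitem{GP}
N.~Gordeev and V.~Popov.
\newblock Automorphism groups of finite dimensional simple algebras.
\newblock {\em Ann. of Math.}, 158, 2003.

\bibitem{KN}
G.~Kempf and L.~Ness.
\newblock The length of vectors in representation spaces.
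\newblock In {\em Algebraic geometry, Copenhagen, 1978}, Lecture Notes in Math. 732, 1979.

\bibitem{LWX}
C.~Li, X.~Wang, and C.~Xu.
\newblock Algebraicity of the metric tangent cones and equivariant K-stability.
\newblock {\em J. Amer. Math. Soc.}, 34, 2021.

\bibitem{Luna}
D.~Luna.
\newblock Slices \'etales.
\newblock {\em M\'em. Soc. Math. France}, 33, 1973.

\bibitem{YM}
Y.~Matsushima.
\newblock Sur la structure du groupe d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e k\"ahl\'erienne.
\newblock {\em Nagoya Math. J.}, 11, 1957.

\bibitem{OSS}
Y.~Odaka, C.~Spotti, and S.~Sun.
\newblock Compact moduli spaces of del Pezzo surfaces and K\"ahler-Einstein metrics.
\newblock {\em J. Differential Geom.}, 102, 2016.

\bibitem{SZ}
R.~Saerens and W.~Zame.
\newblock The isometry groups of manifolds and the automorphism groups of domains.
\newblock {\em Trans. Amer. Math. Soc.}, 301, 1987.

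\bibitem{GS}
G.~Sz\'ekelyhidi.
\newblock The K\"ahler-Ricci flow and K-polystability.
\newblock {\em Amer. J. Math.}, 132, 2010.

\bibitem{GT97}
G.~Tian.
\newblock K\"ahler-Einstein metrics with positive scalar curvature.
\newblock {\em Invent. Math.}, 130, 1997.

\bibitem{GT}
G.~Tian.
\newblock K-stability and K\"ahler-Einstein metrics.
\newblock {\em Comm. Pure Appl. Math.}, 68, 2015.

\bibitem{Xu20}
C.~Xu.
\newblock A minimizing valuation is quasi-monomial.
\newblock {\em Ann. of Math.}, 191, 2020.

\bibitem{Xu}
C.~Xu.
\newblock {\em K-stability of Fano varieties}.
\newblock Cambridge University Press, 2025.

\bibitem{XZ}
C.~Xu and Z.~Zhuang.
\newblock Open problems in K-stability of Fano varieties.
\newblock arXiv:2601.15576, 2026.

\bibitem{ZZ}
Z.~Zhuang.
\newblock Equivariant K-stability and optimal destabilization.
\newblock {\em Invent. Math.}, 226, 2021.

\end{thebibliography}

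\end{document}
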